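\documentclass[11pt]{amsart}
\usepackage[centering,textheight=615pt,textwidth=400pt]{geometry}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\newcommand{\oA}{\overline{A}}
\newcommand{\oF}{\overline{F}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Critical norm blow-up for the Yang--Mills flow]
{Blow-up of the critical curvature norm for the Yang--Mills flow in higher dimensions}
\author{Claude}
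\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Yang--Mills flow over a Riemannian manifold of dimension $n\geq5$. We prove that the scale invariant norm $\|F(\cdot,t)\|_{L^{n/2}}$ of the curvature tends to infinity in every neighborhood of a singular point as $t$ approaches a finite singular time $T$. No symmetry and no bound on the blow-up rate are required, and the structure group is any compact Lie group. For a class of singularities containing all those of type~I, we obtain the lower bound $c|\log(T-t)|^{2/n}$, which is attained by known shrinking solitons.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns singularities of the Yang--Mills flow
\begin{equation}\label{eq:YM}
	\partial_t A=-D_A^*F_A \quad\mbox{ in } M\times[0,T).
\end{equation}
Here $(M,g)$ is an $n$-dimensional Riemannian manifold without boundary, $A(t)$ is a smooth connection on a vector bundle over $M$ with compact structure group, and $F=F_A$ is its curvature. On $\R^n$, the scaling $A(x,t)\mapsto\lambda A(\lambda x,\lambda^2t)$ preserves both the equation and the $L^{n/2}$ norm of $F$. The energy $\int|F|^2$ is therefore critical for $n=4$ and supercritical for $n\geq5$. When $T<\infty$, we call $x_0\in M$ a \emph{singular point} if $|F|$ is unbounded on $U\times[0,T)$ for every neighborhood $U$ of $x_0$.

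Suppose for the moment that $M$ is closed. The energy is then nonincreasing, so that
\begin{equation}\label{eq:energy}
	\sup_{0\leq t<T}\int_M|F(\cdot,t)|^2\leq\Lambda \quad\mbox{ for some }\Lambda<\infty.
\end{equation}
If the maximal existence time $T$ is finite, a singular point exists (see \cite{We04}). The $\eps$-regularity theorem of Chen and Shen \cite{CS94} then shows that the $L^q$ norm of $F$ diverges for every $q>n/2$. For $q=n/2$ it gives only a positive lower bound. This leaves the endpoint question of whether
\begin{equation}\label{eq:CNB}\tag{CNB}
	\lim_{t\to T}\|F(\cdot,t)\|_{L^{n/2}(M)}=\infty
\end{equation}
whenever $T<\infty$.

There are no finite time singularities for $n\leq3$ by R{\aa}de \cite{Ra92}, or for $n=4$ by Waldron \cite{Wal19}. For $n\geq5$ they do occur \cite{DS19,Gr01,Na94}. Their structure has been studied in \cite{CS94,HT04,KS18,We04} and recently in \cite{CCH26}, and continuation criteria on manifolds with special holonomy are given in \cite{OW21}. To our knowledge, \eqref{eq:CNB} has been open for every $n\geq5$, even with $\limsup$ in place of $\lim$. We prove it in the following local form.

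\begin{theorem}\label{th:main}
Let $n\geq5$ and $T<\infty$, and let $A$ be a smooth solution of \eqref{eq:YM} satisfying \eqref{eq:energy}. If $x_0$ is a singular point, then
\[
	\lim_{t\to T}\|F(\cdot,t)\|_{L^{n/2}(U)}=\infty
\]
for every neighborhood $U$ of $x_0$. In particular, \eqref{eq:CNB} holds on every closed manifold of dimension $n\geq5$.
\end{theorem}

We derive this from a more precise statement. For $q\geq2$, put
\[
	N_q(t):=\sup_{x\in U}\,(T-t)^{q-\frac n2}\int_{U\cap B_{\sqrt{T-t}}(x)}|F(\cdot,t)|^q .
\]
If $U$ is small, $N_2$ is always bounded, by the monotonicity formula. The next theorem shows that any better integrability at a single time forces curvature to remain at the corresponding scale up to the singular time.

\begin{theorem}\label{th:persist}
Let $A$, $x_0$ and $U$ be as in Theorem \ref{th:main}, and let $q>2$ and $K>0$. There exists $\eps\in(0,1)$, depending on these data, with the following property. If $0<r\leq\eps$ and $N_q(T-r^2)\leq K$, then
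\[
	\vol\{x\in B_r(x_0);\ |F(x,t)|\geq\eps r^{-2}\}\geq\eps r^n
	\quad\mbox{ for all } T-\eps r^2\leq t<T.
\]
\end{theorem}

Criteria at the critical norm go back to Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS03}, who proved that the $L^3$ norm of a Navier--Stokes flow is unbounded at a singular time. Seregin \cite{Se12} later showed that it tends to infinity. For the harmonic map heat flow, unboundedness of $\|\nabla u\|_{L^n}$ is due to C.~Wang \cite{Wa08}. For $u_t-\Delta u=|u|^{p-1}u$, divergence of the critical norm was proved by Mizoguchi and Souplet \cite{MS19} for type~I blow-up, and by Miura and Takahashi \cite{MT23} for arbitrary blow-up in the energy supercritical range.

Our starting point is the idea of \cite{MT23}, which builds on the theory of defect measures of Lin and Wang \cite{LWbook}. One rescales the solution at the times where the critical norm is bounded. The monotonicity formula makes the defect measure of the rescaled sequence self-similar. It vanishes on the one time slice where a bound is available, and hence it vanishes everywhere. The limit is then a nontrivial self-similar solution which is zero at the final time, and a uniqueness theorem gives a contradiction. For \eqref{eq:YM}, the defect measure records bubbling along sets of codimension four. Our argument departs from \cite{MT23} in three places.

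(i) Because of gauge invariance, integral bounds on $F$ do not directly control $A$. We therefore work with the measures $|F|^2dx$, and construct a limit connection only where the curvature stays bounded. The stress-energy identity shows that these measures converge to a self-similar family on \emph{every} time slice, which includes the distinguished one.

(ii) In \cite{MT23}, regularity of the limit at spatial infinity comes from the finiteness of its critical norm. A bound on $N_q$ gives no decay, and the limit may have singular rays at the final time. We remove them by dimension reduction in the manner of Federer \cite{Fe70} and White \cite{Wh97}. This works because blowing up a self-similar limit at a point of the final slice amounts to translating it, and translation preserves the bound on $N_q$.

(iii) Instead of the backward uniqueness theorem of \cite{ESS03}, we prove a gauge invariant rigidity theorem for ends of shrinking solitons. Its proof adapts Kato's method for the reduced wave equation \cite{Ka59}. For related results on conical ends, see \cite{Be20,LWa14}.

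We next state two further results and add some comments.

\begin{corollary}\label{cor:rate}
In Theorem \ref{th:main}, assume also that $\limsup_{t\to T}N_q(t)<\infty$ for some $q>2$. Then there is $c>0$ such that
\[
	\|F(\cdot,t)\|_{L^{n/2}(U)}\geq c\,|\log(T-t)|^{\frac2n}
\]
for all $t$ close to $T$. In particular, this holds if $(T-t)\|F(\cdot,t)\|_{L^\infty(U)}$ is bounded (type~I), or if $\|F(\cdot,t)\|_{L^{n/2,\infty}(U)}$ is bounded.
\end{corollary}

\begin{corollary}\label{cor:global}
Let $M$ be closed, $n\geq5$, and let $A$ be a smooth solution of \eqref{eq:YM} with maximal existence time $T\leq\infty$. Then either $\|F(\cdot,t)\|_{L^{n/2}(M)}\to\infty$ as $t\to T$, or $T=\infty$ and, for some $t_k\to\infty$, the connections $A(t_k)$ converge smoothly on all of $M$, modulo gauge, to a Yang--Mills connection.
\end{corollary}

\begin{remark}[Optimality of the rate]\label{rem:sharp}
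For $5\leq n\leq9$, Weinkove \cite{We04} gave explicit shrinking solitons on $\R^n$ which are singular at the origin and satisfy $|F|\leq C(|x|^2+T-t)^{-1}$. On $M=U=B_1$ they obey \eqref{eq:energy}, and $\int_{B_1}|F|^{n/2}\leq C|\log(T-t)|$ for $t$ near $T$. So Corollary \ref{cor:rate} is sharp in these dimensions. Logarithmic rates under a bound on the weak critical norm were found in \cite{BP21} for the Navier--Stokes equations and in \cite{BMT24} for the nonlinear heat equation. Without a bound on $N_q$, we obtain divergence but no rate.
\end{remark}

\begin{remark}[Lorentz norms]
Our proof gives Theorem \ref{th:main} with $L^{n/2,\ell}(U)$ in place of $L^{n/2}(U)$ for every $1\leq\ell<\infty$. The solitons in Remark \ref{rem:sharp} show that $\ell=\infty$ must be excluded.
\end{remark}

\subsection*{Organization of the paper}
Section \ref{sec:energy} collects the estimates that come from the weighted energy. Section \ref{sec:defect} constructs blow-up limits and shows that they have no defect measure. Section \ref{sec:rigid} contains the rigidity theorem for solitons. Section \ref{sec:dim} carries out the dimension reduction and proves Theorem \ref{th:persist}. Section \ref{sec:proof} deduces Theorem \ref{th:main} and the corollaries.

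\section{Weighted energy}\label{sec:energy}
The monotonicity formula and the $\eps$-regularity in this section are versions of results in \cite{CS94,Ha93,Na94}. We prove them in the local form that we need. The identity in Lemma \ref{lem:id} will be used again in Section \ref{sec:defect}.

Let $n\geq5$ and $T<\infty$, and let $A$ satisfy \eqref{eq:YM} and \eqref{eq:energy}. Fix $x_0\in M$ and $\rho\in(0,1)$ such that $B_{4\rho}(x_0)$ is a relatively compact convex normal neighborhood. Constants in this section depend only on the geometry of this ball, the structure group, $T$ and $\Lambda$.

We write $\nabla$ for the covariant derivative induced by $A(t)$ and $g$, and we sum over repeated indices in an orthonormal frame. Set
\[
	|F|^2:=\tfrac12\langle F_{ij},F_{ij}\rangle,\qquad
	(\iota_XF)_j:=X_iF_{ij},\qquad
	V_j:=\partial_tA_j=\nabla_iF_{ij}.
\]
Then $\partial_tF_{ij}=\nabla_iV_j-\nabla_jV_i$, and the Weitzenb\"ock formula gives
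\begin{equation}\label{eq:boch}
	(\partial_t-\Delta)|F|^2\leq C(1+|F|)|F|^2 .
\end{equation}
Given a center $(\tilde x,\tilde t)$ with $\tilde x\in B_\rho(x_0)$, we put
\[
	d:=\dist(\tilde x,\cdot),\qquad \tau:=\tilde t-t,\qquad
	Y:=\frac{\nabla d^2}{4\tau},\qquad W:=V-\iota_YF .
\]
We always take $0\leq t<T$ and $0<\tau\leq1$. The case $\tilde t>T$ is allowed.

\begin{lemma}\label{lem:id}
If $\Psi(x,t)$ is smooth and supported in $B_{3\rho}(x_0)$ for each $t$, then
\begin{equation}\label{eq:id}
\begin{aligned}
	\frac{d}{dt}\int|F|^2\Psi
	&=-2\int\Psi|W|^2-2\int\langle\iota_{\nabla\Psi+\Psi Y}F,W\rangle\\
	&\quad+\int|F|^2\Big(\partial_t\Psi-Y\cdot\nabla\Psi+\frac{4-n+O(d^2)}{2\tau}\Psi\Big),
\end{aligned}
\end{equation}
where $O(d^2)$ denotes a function bounded by $Cd^2$.
\end{lemma}

\begin{proof}
Since $\partial_t|F|^2=2\nabla_i\langle F_{ij},V_j\rangle-2|V|^2$, we have
\begin{equation}\label{eq:locen}
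	\frac{d}{dt}\int|F|^2\Psi
	=\int\big(|F|^2\partial_t\Psi-2\Psi|V|^2-2\langle\iota_{\nabla\Psi}F,V\rangle\big).
\end{equation}
The Bianchi identity gives $\nabla_i\langle F_{ik},F_{jk}\rangle=\langle F_{jk},V_k\rangle+\frac12\nabla_j|F|^2$. Hence
\[
	0=\int\big(2\langle\iota_XF,V\rangle+2\langle F_{ik},F_{jk}\rangle\nabla_iX_j-|F|^2\dv X\big)
\]
for every compactly supported vector field $X$. Take $X=\Psi Y$ and add this to \eqref{eq:locen}. The integrand becomes
\[
\begin{aligned}
	&-2\Psi\langle V,W\rangle-2\langle\iota_{\nabla\Psi}F,W\rangle
	+|F|^2(\partial_t\Psi-Y\cdot\nabla\Psi)\\
	&\qquad+\Psi\big(2\langle F_{ik},F_{jk}\rangle\nabla_iY_j-|F|^2\dv Y\big).
\end{aligned}
\]
It remains to insert $V=W+\iota_YF$ and $\nabla_iY_j=(\delta_{ij}+O(d^2))/(2\tau)$.
\end{proof}

Let $\chi$ be a fixed smooth function of $d$ with $0\leq\chi\leq1$, $\chi=1$ for $d\leq\rho$ and $\chi=0$ for $d\geq2\rho$. The weighted energy is
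\[
	\Theta_{(\tilde x,\tilde t)}(t):=\int|F(\cdot,t)|^2\Phi\chi^2,
	\qquad \Phi:=\tau^{\frac{4-n}{2}}e^{-\frac{d^2}{4\tau}}.
\]

\begin{lemma}\label{lem:mono}
There are $C_0,C_1>0$ such that $\cE_{(\tilde x,\tilde t)}:=e^{C_0\sqrt\tau}\,\Theta_{(\tilde x,\tilde t)}+C_1\tau$ satisfies
\begin{equation}\label{eq:mono}
	\frac{d}{dt}\cE_{(\tilde x,\tilde t)}(t)\leq-\int|W|^2\Phi\chi^2 .
\end{equation}
Moreover, for $T/2\leq t<T$, $0<r\leq2\rho$ and $R\geq1$,
\begin{equation}\label{eq:morrey}
	\int_{B_r(\tilde x)}|F(\cdot,t)|^2\leq Cr^{n-4},\qquad
	\int_{\{d\geq R\sqrt\tau\}}|F(\cdot,t)|^2\Phi\chi^2\leq Ce^{-\frac{R^2}{8}}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla\Phi+\Phi Y=0$ and $\partial_t\Phi-Y\cdot\nabla\Phi+\frac{4-n}{2\tau}\Phi=0$. So \eqref{eq:id} with $\Psi=\Phi\chi^2$ and Young's inequality give
\[
	\frac{d\Theta}{dt}\leq-\int|W|^2\Phi\chi^2
	+C\int|F|^2\frac{d^2}{\tau}\Phi\chi^2
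	+C\int_{\{\rho\leq d\leq2\rho\}}|F|^2\frac{\Phi}{\tau}.
\]
The function $\Phi/\tau$ is bounded where $d\geq\rho$ and where $d^2\geq\sqrt\tau$. Elsewhere $d^2/\tau\leq\tau^{-1/2}$. The last two terms are therefore at most $C\tau^{-1/2}\Theta+C\Lambda$, and \eqref{eq:mono} follows.

Let $r_0^2:=\min\{T/2,1/2,\rho^2\}$. For $r\leq r_0$, apply \eqref{eq:mono} with center $(\tilde x,t+r^2)$ between the times $t-r_0^2$ and $t$. By \eqref{eq:energy}, this gives the first bound in \eqref{eq:morrey}. For $r>r_0$ that bound is immediate from \eqref{eq:energy}. Summing it over dyadic annuli gives the second bound.
\end{proof}

\begin{lemma}\label{lem:eps}
There are $\eps_0,r_1\in(0,1)$ and $R_0>1$ with the following property. If $\tilde x\in B_{\rho/2}(x_0)$, $3T/4\leq\tilde t\leq T$, $0<r\leq r_1$ and
\[
	\int_{B_{R_0r}(\tilde x)}|F(\cdot,\tilde t-r^2)|^2\leq\eps_0r^{n-4},
\]
then $|F|\leq64r^{-2}$ in $B_{r/4}(\tilde x)\times[\tilde t-r^2/16,\tilde t)$.
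\end{lemma}

\begin{proof}
Let $y\in B_{r/2}(\tilde x)$, $\tilde t-r^2/4\leq s<\tilde t$ and $0<\lambda\leq r/2$. Apply \eqref{eq:mono} with center $(y,s+\lambda^2)$ between the times $\tilde t-r^2$ and $s$. At the earlier time, $3r^2/4\leq\tau\leq5r^2/4$. Using the hypothesis and \eqref{eq:morrey}, we get
\begin{equation}\label{eq:eta}
	\lambda^{4-n}\int_{B_\lambda(y)}|F(\cdot,s)|^2
	\leq C\big(\eps_0+e^{-R_0^2/C}+r_1^2\big)=:\eta .
\end{equation}
We can make $\eta$ as small as we wish by taking $R_0$ large and then $\eps_0$, $r_1$ small.

Put $\delta(x,t):=r/2-\max\{\dist(x,\tilde x),(\tilde t-t)^{1/2}\}$. Fix $t'<\tilde t$ close to $\tilde t$, and let $(y,s)$ maximize $\delta^2|F|$ on the compact set $\{\delta\geq0,\ t\leq t'\}$. Suppose that the maximum exceeds $4$. Then $\lambda:=|F(y,s)|^{-1/2}<\delta(y,s)/2$. On $Q:=B_\lambda(y)\times[s-\lambda^2,s]$ we have $\delta\geq\delta(y,s)/2$, and so $|F|\leq4\lambda^{-2}$. By \eqref{eq:boch}, the mean value inequality for subsolutions and \eqref{eq:eta},
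\[
	\lambda^{-4}=|F(y,s)|^2\leq C\lambda^{-n-2}\iint_Q|F|^2\leq C\eta\lambda^{-4}.
\]
This is impossible for small $\eta$. Hence $\delta^2|F|\leq4$, and we let $t'\to\tilde t$.
\end{proof}

We also use two standard facts. For the first, see \cite[Section 2]{We04}. The second is Uhlenbeck's theorem \cite{Uh82} combined with the patching of gauges; see \cite[Section 4.4]{DKbook} and \cite{Wal23}.

\begin{lemma}\label{lem:std}
\begin{enumerate}[{\rm(i)}]
\item If a solution of \eqref{eq:YM} satisfies $|F|\leq K$ in $B_{2r}(x)\times[t-4r^2,t)$, then $|\nabla^jF|\leq C_j$ in $B_r(x)\times[t-r^2,t)$ for each $j\geq1$. Here $C_j$ depends only on $j$, $K$, $r$, the structure group and bounds for the metric and its derivatives.
\item Consider a sequence of connections over a manifold $\Omega$ with a fixed compact structure group. If their curvatures and all covariant derivatives of the curvatures are locally uniformly bounded, then a subsequence converges in $C^\infty_\loc$ to a smooth connection on a bundle over $\Omega$, after applying bundle isomorphisms defined on an exhaustion of $\Omega$.
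\end{enumerate}
\end{lemma}

In (i), the equation also bounds $\partial_tF$ and $\partial_tV$. Thus $|F|$ and $|V|$ are Lipschitz in $(x,t)$ on the smaller cylinder, and so is $|W|$ away from $\tau=0$.

\section{Defect measures}\label{sec:defect}
We identify $B_{4\rho}(x_0)$ with a ball in $\R^n$ by normal coordinates at $x_0$. Given $x_k\to x_0$ and $r_k\to0$, let $A_k(t)$, $t<0$, be the pullback of $A(T+r_k^2t)$ under $x\mapsto x_k+r_kx$. It solves \eqref{eq:YM} for the rescaled metric $g_k$, and $g_k$ converges to the Euclidean metric in $C^\infty_\loc(\R^n)$. We write $F_k$ for its curvature and $V_k:=\partial_tA_k$, so that
\[
	|F_k|(x,t)=r_k^2|F|(x_k+r_kx,T+r_k^2t).
\]
In the rescaled variables, balls are Euclidean and $B_R:=B_R(0)$. We impose two conditions, where $q>2$:
\begin{align}
	&\limsup_{k\to\infty}\int_{B_R}|F_k(x,-1)|^qdx<\infty\quad\mbox{ for every }R>0,\label{eq:A1}\\
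	&\lim_{k\to\infty}\Theta_{(x_k,T)}(T+r_k^2t)=\theta
	\quad\mbox{ for some }\theta>0\mbox{ and every }t<0.\label{eq:A2}
\end{align}
The purpose of this section is to describe the limit of such a sequence.

\begin{proposition}\label{pro:limit}
Assume \eqref{eq:A1} and \eqref{eq:A2}. After passing to a subsequence, there are a relatively open set $\cR\subset\R^n\times(-\infty,0]$ and a locally Lipschitz function $f\geq0$ on $\cR$ with the following properties, where $\Sigma_t:=\{x;\ (x,t)\notin\cR\}$.
\begin{enumerate}[{\rm(i)}]
\item For every $t\leq0$, the closed set $\Sigma_t$ has locally finite $\cH^{n-4}$ measure.
\item On each compact subset of $\cR$, every $|\nabla^jF_k|$ is bounded uniformly for large $k$, and $|F_k|\to f$ uniformly. At $t=0$, $|F_k|$ is extended by continuity.
\item For $\lambda>0$, the set $\cR$ is invariant under $(x,t)\mapsto(\lambda x,\lambda^2t)$, and $f(\lambda x,\lambda^2t)=\lambda^{-2}f(x,t)$.
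\item For every $t<0$, $|F_k(\cdot,t)|^2\to f(\cdot,t)^2$ in $L^1_\loc(\R^n)$. Moreover, $f(\cdot,-1)\not\equiv0$.
\item At $t=-1$, $|V_k-\frac12\iota_xF_k|\to0$ locally uniformly in $\R^n\setminus\Sigma_{-1}$.
\item If $z\in\Sigma_0$, then $\int_{B_{2R_0r}(z)}f(x,-r^2)^2dx\geq\eps_0r^{n-4}$ for every $r>0$.
\end{enumerate}
\end{proposition}

By \eqref{eq:morrey}, we may assume that $|F_k(x,-1)|^2dx$ converges weakly to a Radon measure $\mu_{-1}$. This one slice determines all the others.

\begin{lemma}\label{lem:ss}
For every $t<0$, the measures $|F_k(x,t)|^2dx$ converge weakly to the measure $\mu_t$ given on Borel sets $D$ by
\begin{equation}\label{eq:ss}
	\mu_t(\sqrt{-t}\,D)=(-t)^{\frac{n-4}{2}}\mu_{-1}(D).
\end{equation}
Moreover, $\mu_t(B_R)\leq CR^{n-4}$ for all $R>0$.
\end{lemma}

\begin{proof}
Let $Y_k$ and $W_k$ be the fields $Y$ and $W$ for $A_k$ and $g_k$ with center $(0,0)$, so that $\tau=-t$. By \eqref{eq:A2}, $\cE_{(x_k,T)}(T+r_k^2t)\to\theta$ for every $t<0$. Integrating \eqref{eq:mono} and rescaling, we obtain
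\begin{equation}\label{eq:W0}
	|W_k|\to0\quad\mbox{ in }L^2_\loc(\R^n\times(-\infty,0)).
\end{equation}
For $\varphi\in C_0^\infty(\R^n)$, the function $\Psi:=\tau^{(4-n)/2}\varphi(x/\sqrt\tau)$ satisfies
\[
	\partial_t\Psi-\frac{x}{2\tau}\cdot\nabla\Psi+\frac{4-n}{2\tau}\Psi=0 .
\]
Use it in the rescaled form of \eqref{eq:id}, and integrate between the times $-1$ and $t$. The first two terms tend to zero by \eqref{eq:W0} and \eqref{eq:morrey}. So does the third, because $Y_k\to x/(2\tau)$ locally uniformly and $O(d^2)$ becomes $O(r_k^2|x|^2)$. Therefore
\[
	(-t)^{\frac{4-n}{2}}\int|F_k(x,t)|^2\varphi\Big(\frac{x}{\sqrt{-t}}\Big)dx\to\int\varphi\,d\mu_{-1}.
\]
Together with \eqref{eq:morrey}, this proves the lemma.
\end{proof}

Define $\cR$ to be the set of points of $\R^n\times(-\infty,0]$ that have a neighborhood $O$ with $\limsup_{k\to\infty}\sup_{O\cap\{t<0\}}|F_k|<\infty$.

\begin{lemma}\label{lem:reg}
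Let $x\in\R^n$ and $t\leq0$, and put $t_r:=\min\{t+r^2/32,0\}-r^2$. Then $(x,t)\in\cR$ if and only if
\[
	\mu_{t_r}\big(\overline{B_{2R_0r}(x)}\big)<\eps_0r^{n-4}\quad\mbox{ for some }r>0 .
\]
\end{lemma}

\begin{proof}
If $(x,t)\in\cR$, the left side is $O(r^n)$ as $r\to0$. Conversely, suppose that the inequality holds. By Lemma \ref{lem:ss}, for all large $k$ we can apply Lemma \ref{lem:eps} with center $(x_k+r_kx,\,T+r_k^2(t_r+r^2))$ and radius $r_kr$. It gives $|F_k(y,s)|\leq64r^{-2}$ whenever $|y-x|<r/8$, $|s-t|<r^2/32$ and $s<0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:limit}]
Fix $t\leq0$ and $R>0$, and let $0<r\leq1$. By Lemmas \ref{lem:ss} and \ref{lem:reg}, a disjoint family of closed balls of radius $2R_0r$ centered in $\Sigma_t\cap B_R$ has at most $C_Rr^{4-n}$ members. Doubling the balls of a maximal family covers $\Sigma_t\cap B_R$. This proves (i).

Lemma \ref{lem:std}~(i) and the Arzel\`a--Ascoli theorem give $f$ and (ii) along a subsequence. The functions $|W_k|$ are locally equi-Lipschitz on $\cR\cap\{t<0\}$, so \eqref{eq:W0} gives (v). The criterion in Lemma \ref{lem:reg} is dilation invariant by \eqref{eq:ss}, and hence so is $\cR$. Since $\mu_t=f(x,t)^2dx$ on $\R^n\setminus\Sigma_t$, \eqref{eq:ss} gives (iii) for $t<0$. It extends to $t=0$ by continuity.

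The set $\Sigma_t$ has Lebesgue measure zero, so we may define the defect measure
\[
	\nu_t:=\mu_t-f(x,t)^2dx\geq0\qquad(t<0).
\]
By \eqref{eq:ss} and (iii), $\nu_t(\sqrt{-t}\,D)=(-t)^{(n-4)/2}\nu_{-1}(D)$. At $t=-1$, the functions $|F_k|^2$ converge almost everywhere, and they are locally equi-integrable by \eqref{eq:A1}. Vitali's convergence theorem gives $\nu_{-1}=0$. Therefore $\nu_t=0$ for every $t<0$. Scheff\'e's lemma now gives the convergence in (iv), and Lemma \ref{lem:reg} gives (vi).

Finally, this convergence and the tail estimate in \eqref{eq:morrey} show that
\begin{equation}\label{eq:theta}
\begin{aligned}
	\vartheta(z,t)&:=\lim_{k\to\infty}\Theta_{(x_k+r_kz,T)}(T+r_k^2t)\\
	&\phantom{:}=(-t)^{\frac{4-n}{2}}\int_{\R^n}f(x,t)^2e^{-\frac{|x-z|^2}{4(-t)}}dx
\end{aligned}
\end{equation}
for $z\in\R^n$ and $t<0$. Since $\vartheta(0,-1)=\theta>0$, we have $f(\cdot,-1)\not\equiv0$.
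\end{proof}

\section{Rigidity of shrinking solitons}\label{sec:rigid}
By Proposition \ref{pro:limit}~(v), a limit of $A_k(-1)$ satisfies the soliton equation
\begin{equation}\label{eq:sol}
	\nabla_iF_{ij}=\tfrac12x_iF_{ij}
\end{equation}
on an open subset of Euclidean space. The natural decay rate of its curvature is $|x|^{-2}$. We show that an end with decay $|x|^{-4}$ is flat.

\begin{proposition}\label{pro:rigid}
Let $m\geq2$ and $R>0$. Suppose that a smooth connection over $\{x\in\R^m;\ |x|>R\}$ satisfies \eqref{eq:sol}, $|F|\leq C|x|^{-4}$ and $|\nabla F|\leq C$. Then $F=0$ outside a sufficiently large ball.
\end{proposition}

\begin{lemma}\label{lem:ell}
If \eqref{eq:sol} holds, then, with $\Delta:=\nabla_k\nabla_k$,
\begin{equation}\label{eq:ell}
	\big|\Delta F-\tfrac12x_k\nabla_kF-F\big|\leq C|F|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The Bianchi identity reads $\nabla_kF_{ij}=\nabla_iF_{kj}-\nabla_jF_{ki}$. Apply $\nabla_k$ and commute derivatives. Up to terms quadratic in $F$, we find that $\Delta F_{ij}$ equals
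\[
	\tfrac12\nabla_i(x_kF_{kj})-\tfrac12\nabla_j(x_kF_{ki})=F_{ij}+\tfrac12x_k\nabla_kF_{ij}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:rigid}]
Write $x=r\omega$ with $r=e^s$ and $\omega\in S^{m-1}$. Regard the Cartesian components $\sigma:=(F_{ij})_{i<j}$ as a section of a direct sum of copies of the adjoint bundle. A prime denotes the covariant derivative in $s$. Let $\nabla_S$ and $\Delta_S$ be the covariant gradient and Laplacian in $\omega$, and let $\|\cdot\|$ be the norm of $L^2(S^{m-1})$. Multiplying \eqref{eq:ell} by $r^2$ gives
\[
	\Big|\sigma''+\Big(m-2-\frac{r^2}{2}\Big)\sigma'+\Delta_S\sigma-r^2\sigma\Big|\leq C|\sigma| .
\]
Let $h(s)$ be a smooth function whose derivative $a:=h'$ satisfies
\begin{equation}\label{eq:a}
	a\geq\tfrac52,\qquad-\tfrac1{10}\leq a'\leq0 .
\end{equation}
Then $v:=e^h\sigma$ satisfies
\begin{equation}\label{eq:v}
	|v''-bv'+\Delta_Sv+cv|\leq C|v|
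\end{equation}
with $C$ independent of $h$, where
\[
	b:=2a-(m-2)+\frac{r^2}{2},\qquad c:=a^2-(m-2)a+\frac{a-2}{2}r^2 .
\]
Note that $c'=(a-2)r^2+a'b$ and $a-2\geq a/5$. For $r$ larger than a constant depending only on $m$, we therefore have
\begin{equation}\label{eq:bc}
	\frac{r^2}{4}\leq b\leq ar^2,\qquad c'\geq\frac{ar^2}{10},\qquad c\leq a^2r^2 .
\end{equation}

Consider
\[
	H(s):=\|v'\|^2-\|\nabla_Sv\|^2+c\|v\|^2 .
\]
The commutator of the derivatives in $s$ and in $\omega$ is the curvature evaluated on two vectors of length $r$, so its norm is at most $Cr^2|F|\leq Cr^{-2}$. Differentiate $H$, integrate by parts on $S^{m-1}$ and use \eqref{eq:v}. This gives
\[
	H'\geq2b\|v'\|^2+c'\|v\|^2-C\|v'\|\|v\|-Cr^{-2}\|\nabla_Sv\|\|v\| .
\]
Where $H>0$, we have $\|\nabla_Sv\|\leq\|v'\|+ar\|v\|$. The two error terms are then at most $C(\|v'\|^2+a\|v\|^2)$. By \eqref{eq:bc}, there is $R_1>R$, \emph{independent of $h$}, such that
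\begin{equation}\label{eq:H}
	H'\geq\frac{r^2}{4}\|v'\|^2\quad\mbox{ whenever }r\geq R_1\mbox{ and }H>0 .
\end{equation}

Suppose that $\|\sigma(s_1)\|>0$ for some $s_1\geq\log R_1$. Since
\[
	e^{-2h}H\geq c\|\sigma\|^2-\|\nabla_S\sigma\|^2,
\]
we have $H(s_1)>0$ if $a(s_1)$ is large. Fix such a value of $a(s_1)$. Then let $a$ decrease, subject to \eqref{eq:a}, so that $a=5/2$ for all large $s$. By \eqref{eq:H}, $H(s)\geq H(s_1)>0$ for all $s\geq s_1$.

For large $s$, $e^h$ is a constant multiple of $r^{5/2}$. The bounds on $F$ and $\nabla F$ give
\[
	c\|v\|^2=O(r^{-1}),\qquad\|v'\|^2=O(r^7),
\]
so $H=O(r^7)$. The first bound also shows that $\|v'\|^2\geq H/2$ for large $s$. Then \eqref{eq:H} gives $H'\geq r^2H/8$, and $H$ grows faster than any power of $r$. This contradiction shows that $\sigma=0$ for $r\geq R_1$.
\end{proof}

\section{Dimension reduction}\label{sec:dim}
In this section we prove Theorem \ref{th:persist}. Suppose that it fails for $\eps=1/k$ for all large $k$. Then there are $r_k\to0$ and negative numbers $s_k\to0$ such that
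\begin{equation}\label{eq:Nk}
	N_q(T-r_k^2)\leq K,
\end{equation}
and such that the rescaled flows centered at $x_k=x_0$ satisfy
\begin{equation}\label{eq:small}
	|F_k(\cdot,s_k)|\to0\quad\mbox{ in measure on }B_1 .
\end{equation}
By \eqref{eq:Nk}, condition \eqref{eq:A1} holds for \emph{every} choice of centers $x_k\to x_0$.

Consider a subsequence of $(r_k,s_k)$, centers $x_k\to x_0$ and a linear subspace $L\subset\R^n$. We call these data \emph{admissible} if \eqref{eq:A2} holds and
\begin{equation}\label{eq:adm}
	|F_k(\cdot,s_k)|\to0,\qquad|\iota_\xi F_k(\cdot,-1)|\to0\quad\mbox{ for each }\xi\in L,
\end{equation}
locally in measure on $\R^n$. Admissibility is inherited by subsequences.

\begin{lemma}\label{lem:exist}
Admissible data exist.
\end{lemma}

\begin{proof}
Take $x_k=x_0$ and $L=\{0\}$. By \eqref{eq:mono}, $\Theta_{(x_0,T)}(t)$ has a limit $\theta$ as $t\to T$. Since $x_0$ is singular, Lemma \ref{lem:eps} gives $\theta>0$. So \eqref{eq:A2} holds, and we apply Proposition \ref{pro:limit}. By (ii) and \eqref{eq:small}, $f(\cdot,0)=0$ in $B_1\setminus\Sigma_0$. By (iii), $f(\cdot,0)=0$ in $\R^n\setminus\Sigma_0$. Hence $|F_k(\cdot,s_k)|\to0$ almost everywhere, by (i) and (ii).
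\end{proof}

Choose admissible data for which $\dim L$ is as large as possible. Pass to the subsequence given by Proposition \ref{pro:limit}, and let $\cR$, $\Sigma_t$ and $f$ be as there. By \eqref{eq:adm},
\begin{equation}\label{eq:trace}
	f(\cdot,0)=0\quad\mbox{ in }\R^n\setminus\Sigma_0 .
\end{equation}

\begin{lemma}\label{lem:spine}
$\Sigma_0\subset L$.
\end{lemma}

\begin{proof}
Suppose that $z\in\Sigma_0\setminus L$. The function $\vartheta(z,t)$ in \eqref{eq:theta} is nonincreasing in $t$ by \eqref{eq:mono}. Its limit $\theta'$ as $t\to0$ is positive by Proposition \ref{pro:limit}~(vi). By (iii), $\vartheta(jz,t)=\vartheta(z,t/j^2)$ for $j\geq1$. Hence
\begin{equation}\label{eq:thetaj}
	\vartheta(jz,-j)\to\theta',\qquad\vartheta(jz,-1/j)\to\theta'\qquad\mbox{ as }j\to\infty .
\end{equation}
Let $\{\xi_\alpha\}$ be a basis of $L$. By \eqref{eq:adm} and Proposition \ref{pro:limit}~(i) and (v), the functions
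\[
	\psi_k:=|F_k(\cdot,s_k)|+\sum_\alpha|\iota_{\xi_\alpha}F_k(\cdot,-1)|
	+\big|V_k-\tfrac12\iota_xF_k\big|(\cdot,-1)
\]
tend to zero locally in measure. We can therefore choose $k_1<k_2<\cdots$ such that, for $k=k_j$,
\begin{gather}
	jr_k\leq\frac1j,\qquad\int_{B_j(jz)}\min\{1,\psi_k\}\,dx\leq\frac1j,\label{eq:diag1}\\
	\big|\Theta_{(x_k+jr_kz,T)}(T+r_k^2t)-\vartheta(jz,t)\big|\leq\frac1j
	\quad\mbox{ for }t=-j\mbox{ and }t=-\frac1j.\label{eq:diag2}
\end{gather}

Keep the scales $r_{k_j}$ and the times $s_{k_j}$, and move the centers to $x_j':=x_{k_j}+jr_{k_j}z$. Then $x_j'\to x_0$, and the new rescaled flows are $A_j'(x,t)=A_{k_j}(x+jz,t)$. By \eqref{eq:thetaj}, \eqref{eq:diag2} and $jr_{k_j}^2\to0$, the monotone quantity $\cE_{(x_j',T)}(T+r_{k_j}^2t)$ tends to $\theta'$ at both $t=-j$ and $t=-1/j$. So the new sequence satisfies \eqref{eq:A2} with the constant $\theta'$. By \eqref{eq:diag1}, it also satisfies \eqref{eq:adm} for $L$.

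At $t=-1$ we have
\[
	j\,|\iota_zF_j'|\leq2\big|V_j'-\tfrac12\iota_{x+jz}F_j'\big|+2|V_j'|+|\iota_xF_j'| .
\]
The first term on the right tends to zero locally in measure, by \eqref{eq:diag1}. Apply Proposition \ref{pro:limit} to $A_j'$. Along a subsequence, the other two terms are locally uniformly bounded off a closed set of measure zero. Thus $|\iota_zF_j'(\cdot,-1)|\to0$ locally in measure. We have found admissible data with the subspace $L\oplus\R z$, contrary to the choice of $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:persist}]
Let $\Omega:=\R^n\setminus\Sigma_{-1}$. This open set is connected, because $\cH^{n-1}(\Sigma_{-1})=0$. By Lemma \ref{lem:std}~(ii), a subsequence of $A_k(-1)$ converges, modulo gauge, to a smooth connection $\oA$ over $\Omega$. Its curvature $\oF$ satisfies \eqref{eq:sol}, $|\oF|=f(\cdot,-1)$, and $\iota_\xi\oF=0$ for $\xi\in L$. The Bianchi identity then gives $\nabla_\xi\oF=0$ for $\xi\in L$. We shall show that $\oF\equiv0$, which contradicts Proposition \ref{pro:limit}~(iv).

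Let $m:=\dim L^\perp$. If $m\leq1$, then $\oF\equiv0$ because it is a two-form annihilated by $L$. Let $m\geq2$, and let $S$ be the unit sphere of $L^\perp$. By Lemma \ref{lem:spine}, $S\times\{0\}\subset\cR$. So for some $\delta>0$ the compact set
\[
	\{(x,t);\ \dist(x,S)\leq\delta,\ -2\delta^2\leq t\leq0\}
\]
lies in $\cR$. On this set $f$ is Lipschitz, and \eqref{eq:trace} gives $f(x,t)\leq C|t|$.

Let $y\in L^\perp$ with $|y|>1/\delta$. Dilating by $|y|$ and using Proposition \ref{pro:limit}~(iii), we see that $\overline{B_1(y)}\times[-2,-1]\subset\cR$ and that $f\leq C|y|^{-4}$ there. Apply Lemma \ref{lem:std}~(i) to $A_k$ on this cylinder and let $k\to\infty$. We obtain
\[
	|\oF(y)|\leq C|y|^{-4},\qquad|\nabla\oF(y)|\leq C,
\]
with $C$ independent of $y$.

Since $\iota_\xi\oF=0$ in $\Omega$ for $\xi\in L$, the restriction of $\oA$ to $\{y\in L^\perp;\ |y|>1/\delta\}$ satisfies \eqref{eq:sol} in dimension $m$. By Proposition \ref{pro:rigid}, $\oF(y)=0$ for all large $y\in L^\perp$. As $\nabla_\xi\oF=0$ for $\xi\in L$, it follows that $\oF$ vanishes on a nonempty open subset of $\Omega$.

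In any local trivialization, \eqref{eq:ell} gives $|\sum_i\partial_i^2\oF|\leq C(|\oF|+|\partial\oF|)$ on compact sets. By Aronszajn's theorem \cite{Ar57}, a smooth vector-valued solution of such an inequality on a connected open set vanishes identically if it vanishes on a nonempty open subset. Since $\Omega$ is connected, $\oF\equiv0$.
\end{proof}

\section{Proof of main theorem}\label{sec:proof}
Shrinking $U$, we may assume that it is relatively compact. For $1\leq\ell<\infty$ we write
\[
	\|F(\cdot,t)\|_{L^{n/2,\ell}(U)}^\ell=\int_0^\infty\big(w^{2/n}F^*(w,t)\big)^\ell\,\frac{dw}{w},
\]
where $F^*(\cdot,t)$ is the decreasing rearrangement of $|F(\cdot,t)|$ on $U$. The choice $\ell=n/2$ gives the $L^{n/2}$ norm. For $2<q<n/2$ and $t$ close to $T$, H\"older's inequality in Lorentz spaces gives
\begin{equation}\label{eq:holder}
	N_q(t)\leq C\|F(\cdot,t)\|_{L^{n/2,\infty}(U)}^q\leq C\|F(\cdot,t)\|_{L^{n/2,\ell}(U)}^q .
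\end{equation}
Such an exponent $q$ exists precisely because $n\geq5$.

Each scale to which Theorem \ref{th:persist} applies contributes a fixed amount to the critical norm.

\begin{lemma}\label{lem:count}
Let $q$, $K$ and $\eps$ be as in Theorem \ref{th:persist}, with $\eps$ so small that $B_\eps(x_0)\subset U$. Suppose that $\lambda_1,\dots,\lambda_J\in(0,\eps]$ satisfy $\lambda_{j+1}\leq\lambda_j/2$ and $N_q(T-\lambda_j^2)\leq K$. Then
\[
	\|F(\cdot,t)\|_{L^{n/2,\ell}(U)}^\ell\geq cJ\quad\mbox{ for }T-\eps\lambda_J^2\leq t<T,
\]
where $c>0$ depends only on $n$, $\ell$ and $\eps$.
\end{lemma}

\begin{proof}
By Theorem \ref{th:persist}, $F^*(w,t)\geq\eps\lambda_j^{-2}$ for $w<\eps\lambda_j^n$. Hence $w^{2/n}F^*(w,t)\geq\eps(\eps/2)^{2/n}$ on each interval $(\eps\lambda_j^n/2,\eps\lambda_j^n)$. These $J$ intervals are disjoint, and each has measure $\log2$ with respect to $dw/w$.
\end{proof}

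\begin{proof}[Proof of Theorem \ref{th:main}]
Let $1\leq\ell<\infty$, and suppose that $\|F(\cdot,t_j)\|_{L^{n/2,\ell}(U)}$ is bounded for some sequence $t_j\to T$. Fix $q\in(2,n/2)$. By \eqref{eq:holder}, $N_q(t_j)\leq K$ for some $K$. Take $\eps$ as in Lemma \ref{lem:count}. Passing to a subsequence, we may assume that $\lambda_j:=\sqrt{T-t_j}$ satisfies $\lambda_1\leq\eps$ and $\lambda_{j+1}\leq\lambda_j/2$. Then Lemma \ref{lem:count} gives
\[
	\liminf_{t\to T}\|F(\cdot,t)\|_{L^{n/2,\ell}(U)}^\ell\geq cJ
\]
for every $J$. This contradicts the bound at the times $t_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rate}]
Choose $K>\limsup_{t\to T}N_q(t)$ and the corresponding $\eps$. There is $\lambda_0\leq\eps$ such that $N_q(T-r^2)\leq K$ for all $r\leq\lambda_0$. Given $t$ near $T$, apply Lemma \ref{lem:count} with $\ell=n/2$, $\lambda_j=2^{-j}\lambda_0$, and the largest $J$ for which $\eps\lambda_J^2\geq T-t$. Since $J\geq c|\log(T-t)|$, the lower bound follows. In the type~I case every $N_q$ is bounded, and the case of $L^{n/2,\infty}$ is covered by \eqref{eq:holder}.
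\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
Suppose that $\|F(\cdot,t_k)\|_{L^{n/2}(M)}$ is bounded for some $t_k\to T$. By Theorem \ref{th:main}, $T=\infty$. The energy identity gives $\int_{t_k-1}^{t_k+1}\int_M|V|^2\to0$. By \eqref{eq:locen}, along a subsequence the measures $|F(\cdot,t_k+t)|^2\,d\vol$ converge weakly to one and the same measure $\mu$ for all $|t|\leq1$.

Apply Lemma \ref{lem:eps} to the flows $A(t_k-4+\cdot)$ on $[0,5)$. Its constants are uniform in $k$ and, by compactness, over $M$. Let $\Sigma$ be the set of $x\in M$ such that $\mu(\overline{B_{R_0r}(x)})\geq\eps_0r^{n-4}$ for all $r\leq r_1$. If $x\notin\Sigma$, then $|F|$ is bounded on a fixed neighborhood of $(x,t_k)$ for large $k$, as in Lemma \ref{lem:reg}. The covering argument used for Proposition \ref{pro:limit}~(i) shows that $\Sigma$ has measure zero.

By Lemma \ref{lem:std}~(i), a subsequence of $|F(\cdot,t_k)|$ converges almost everywhere to a function $f$. Fatou's lemma gives $f\in L^{n/2}(M)$. Since $n/2>2$, Vitali's theorem gives $\mu=f^2\,d\vol$. By H\"older's inequality, for every $x\in M$,
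\[
	r^{4-n}\mu\big(\overline{B_{R_0r}(x)}\big)\leq C\|f\|_{L^{n/2}(B_{R_0r}(x))}^2\to0\quad\mbox{ as }r\to0 .
\]
Hence $\Sigma$ is empty. By Lemma \ref{lem:std}, a subsequence of $A(t_k)$ converges smoothly on $M$ modulo gauge. The functions $|V|$ are equi-Lipschitz near the times $t_k$, and their space-time $L^2$ norms there tend to zero. So $V(\cdot,t_k)\to0$ uniformly, and the limit is a Yang--Mills connection.
\end{proof}

\end{document}
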